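\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Graph manifolds and ribbon homology cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baldwin and Sivek conjectured that every knot has finitely many predecessors under ribbon concordance, and this is known for fibered knots. We prove the corresponding statement for graph manifolds under ribbon rational homology cobordism. More generally, we show that the predecessors of any closed 3-manifold are determined, up to finite ambiguity, by the set of their hyperbolic pieces. It follows that an arborescent knot has finitely many hyperbolic predecessors.
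\end{abstract}

\maketitle

\section{Introduction}

Let $Y'$ and $Y$ be closed, connected, oriented 3-manifolds. A cobordism $W$ from $Y'$ to $Y$ is ribbon if it can be built from $Y'\times I$ using only 1-handles and 2-handles. When there is such a $W$ with $H_*(W,Y';\Q)=0$, we write $Y'\le Y$ and call $Y'$ a predecessor of $Y$. This relation was studied by Daemi, Lidman, Vela-Vick and Wong \cite{DLVW}, and it is modelled on Gordon's ribbon concordance \cite{Gordon}. If a knot $J$ is ribbon concordant to $K$, written $J\le K$, then the branched double covers satisfy $\Sigma(J)\le\Sigma(K)$.

A predecessor is expected to be simpler than its successor. Agol \cite{AgolRibbon} proved that ribbon concordance is a partial order, and versions for 3-manifolds were proved by Friedl, Misev and Zentner \cite{FMZ} and by Huber \cite{HuberOrder}. Gordon asked whether every descending chain of knots stops, and Baldwin and Sivek \cite{BS} conjectured that in fact every knot has finitely many predecessors. Recently, Baldwin, Hanselman and Sivek \cite{BHS} showed that every knot has finitely many fibered predecessors. This proves the conjecture for fibered knots, a case obtained independently by Agol and Ren \cite{AR}. For closed manifolds, Huber \cite{HuberLens} determined the ribbon cobordisms between connected sums of lens spaces, and restrictions on the geometry of a predecessor were given in \cite{DLVW}.

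However, the finiteness proofs for fibered knots work by controlling a monodromy, which a rational homology sphere does not have. The rank inequalities in Floer homology \cite{Zemke,DLVW} are not enough on their own either. For example, the branched double covers of the pretzel knots $P(3,-3,n)$ form an infinite family of L-spaces with $|H_1|=9$.

In this paper we prove finiteness results which need no fibration. By the hyperbolic pieces of a closed 3-manifold we mean the hyperbolic pieces in the JSJ decompositions of its prime summands, including closed hyperbolic summands. A graph manifold is a manifold with no hyperbolic pieces. Our main theorem is the following.

\begin{thm}\label{Main}
Let $Y$ be a closed oriented 3-manifold, and let $\HH$ be a finite set of hyperbolic 3-manifolds of finite volume. Then only finitely many predecessors of $Y$ have all their hyperbolic pieces in $\HH$.
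\end{thm}

Taking $\HH$ empty, we see that every closed 3-manifold has finitely many predecessors which are graph manifolds. When $Y$ is itself a graph manifold, this accounts for all of its predecessors.

\begin{thm}\label{Graph}
Every closed oriented graph manifold has finitely many predecessors.
\end{thm}

This applies to all Seifert fibered spaces and all plumbed 3-manifolds, and it rules out infinite descending chains below them. The analogous statement for degree one maps is due to Derbez \cite{Derbez}. For knots we get the following.

\begin{cor}\label{Knots}
Let $K$ be an arborescent knot. Then the knots $J\le K$ have finitely many branched double covers, and only finitely many of them are hyperbolic. For an arbitrary knot $K$, only finitely many hyperbolic arborescent knots satisfy $J\le K$.
\end{cor}

We do not prove that every closed 3-manifold has finitely many predecessors, nor the full conjecture for knots. Theorem \ref{Main} reduces the former to a statement about hyperbolic pieces, and our argument does not bound their volumes or exclude short geodesics in them.

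One step of our argument resembles Kang's proof \cite{Kang} that ribbon concordances are injective on a large class of link TQFTs. He shows that such a theory cannot see a tube passing through a newly born unknot, and then removes these passings one at a time until the concordance is untangled. In our step, a signed count of flat $U(N)$-connections is likewise unchanged by untangling moves. The outcome is that every flat unitary bundle on $Y'$ extends over $W$. This fact is due to Gerstenhaber and Rothaus \cite{GR}, and it was used in \cite{Gordon,DLVW,AgolRibbon}. The new point is to use it for all $N$ at once. It bounds the rho invariants and twisted Betti numbers of every predecessor linearly in $N$, and we show that such bounds pin down everything but the hyperbolic pieces. The idea of measuring the complexity of a 3-manifold by rho invariants is due to Cha \cite{Cha}.

\section{Rho invariants and bounded 3-manifolds}

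\subsection{Boundedness}

All 3-manifolds are compact and oriented. A \emph{bundle} is a flat unitary bundle of finite constant rank, which we identify with its holonomy. For a bundle $V$ of rank $N$ on a closed, possibly disconnected, 3-manifold $M$, the rho invariant $\rho(M,V)=\eta(M,V)-N\eta(M)$ is defined in \cite{APS} using the odd signature operator. It has the following properties.
\begin{itemize}
\item[(R1)] It is additive under direct sums and disjoint unions, it changes sign with the orientation, and $\rho(M,\bar V)=\rho(M,V)$.
\item[(R2)] If $M=\partial Z$ and $V$ extends over $Z$, then $\rho(M,V)=N\sigma(Z)-\sigma(Z;V)$ \cite[Theorem 2.4]{APS}.
\item[(R3)] If $\pi:\tilde M\to M$ is a finite cover and $V$ is a bundle of rank $N$ on $\tilde M$, then $\rho(\tilde M,V)=\rho(M,\pi_*V)-N\rho(M,\pi_*\C)$.
\end{itemize}
Property (R3) holds because $\eta(\tilde M,V)=\eta(M,\pi_*V)$. By (R1), the rho invariant of the double of a bundle on a manifold with boundary is zero. In particular $\rho$ vanishes on $S^1\times S^2$.

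\begin{defn}
A closed connected 3-manifold $Y$ is \emph{$C$-bounded} if the torsion subgroup of $H_1(Y;\Z)$ has order at most $C$, and every bundle $V$ of rank $N$ on $Y$ satisfies
\[
|\rho(Y,V)|\le CN,\qquad \dim H_1(Y;V)\le CN .
\]
\end{defn}

By (R3) and Shapiro's lemma, a cover $\tilde Y$ of degree $d$ of a $C$-bounded manifold satisfies
\begin{equation}\label{cover}
b_1(\tilde Y)\le Cd,\qquad |\rho(\tilde Y,V)|\le 2CdN
\end{equation}
for every bundle $V$ of rank $N$ on $\tilde Y$. The next lemma is the estimate of Cheeger and Gromov \cite{CG}, stated for bundles of finite rank.

\begin{lem}\label{CGlem}
Every closed connected 3-manifold $Y$ is $C$-bounded for some $C$.
\end{lem}

\begin{proof}
If $\pi_1Y$ has $r$ generators, then $\dim H_1(Y;V)\le rN$. For the rho invariant, fix a metric and let $D_V$ be the twisted odd signature operator. By \cite{BF},
\[
\eta(Y,V)=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\Tr\bigl(D_Ve^{-tD_V^2}\bigr)\,dt .
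\]
Lifting to the universal cover, we can write the trace as $\sum_{g\in\pi_1Y}\operatorname{tr}V(g)\,a_g(t)$, where $a_g(t)$ does not depend on $V$. The Gaussian bounds for the heat kernel give a constant $c$, independent of $V$, with $\sum_{g\ne1}|a_g(t)|\le ce^{-1/ct}$ for $t\le1$. In the same way they give $\Tr e^{-D_V^2}\le cN$.

The term $g=1$ cancels in $\rho(Y,V)$, so the range $t\le1$ contributes $O(N)$. In the range $t\ge1$, an eigenvalue $\lambda$ contributes at most $e^{-\lambda^2}$ in absolute value. So this range also contributes $O(N)$.
\end{proof}

\subsection{Cutting along tori}

The rho invariant is additive along tori up to a bounded error. This is a crude form of Wall's nonadditivity theorem \cite{Wall}.

\begin{lem}\label{Three}
Let $A_1,A_2,A_3$ be 3-manifolds whose boundaries are identified with a union $F$ of $k$ tori. Suppose that they carry bundles of rank $N$ which are identified over $F$. Then
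\[
|\rho(A_1\cup-A_2)+\rho(A_2\cup-A_3)+\rho(A_3\cup-A_1)|\le 8kN .
\]
\end{lem}

\begin{proof}
Attach the manifolds $A_j\times I$ to $F\times D^2$ along the products of $F$ with three disjoint arcs in $\partial D^2$. The result $Z$ carries a bundle $V$, and its boundary consists of the three manifolds in the statement. Each $A_j$ can be pushed into $\partial Z$, so the image of $H_2(\sqcup A_j;V)$ lies in the radical of the intersection form. Moreover $H_2(Z,\sqcup A_j;V)\cong H_1(F;V)^{\oplus2}$ has dimension at most $4kN$. Hence $|\sigma(Z;V)|\le4kN$, and likewise $|\sigma(Z)|\le4k$. Now apply (R2).
\end{proof}

\begin{cor}\label{Cut}
Let $V$ be a bundle of rank $N$ on a closed manifold $M$, and let $T_1,\dots,T_k\subset M$ be disjoint tori. For each side of each $T_j$, choose a slope with trivial holonomy. Let $M'$ be obtained by cutting along the tori and filling each side along its slope. Let $L_j$ be the union of the two solid tori attached at $T_j$, glued along $T_j$. Then
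\[
\Bigl|\rho(M,V)-\rho(M',V)-\sum_j\rho(L_j,V)\Bigr|\le16kN,
\]
where the orientation of $L_j$ depends only on the oriented collar of $T_j$ and the two slopes.
\end{cor}

\begin{proof}
Apply Lemma \ref{Three}, taking $-A_2$ to be the union of the collars, $A_1$ its complement, and $-A_3$ the union of the $2k$ solid tori.
\end{proof}

If the two slopes are $\alpha$ and $\beta$, then $L_j$ is a lens space whose fundamental group has order $\Delta(\alpha,\beta)$, their geometric intersection number. When $\alpha=\beta$ it is $S^1\times S^2$.

\subsection{Lens spaces}

Let $L$ be a lens space with $|\pi_1L|=p$, and put $\zeta=e^{2\pi i/p}$. Let $f(k)$ be the rho invariant of the character which sends the core of a fixed Heegaard solid torus to $\zeta^k$. By \cite[Proposition 2.12]{APS}, there is a $q$ prime to $p$ with $L=\pm L(p,q)$ and
\begin{equation}\label{lens}
f(k)=\pm\frac1p\sum_{j=1}^{p-1}\cot\frac{\pi j}p\,\cot\frac{\pi qj}p\,(\zeta^{jk}-1).
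\end{equation}

\begin{lem}\label{Lens}
The function $f$ has the following properties.
\begin{enumerate}
\item $|f(k)-f(k-1)|\le2$ for all $k$.
\item $\max_k|f(k)|^2\ge\frac1{256}\log\frac p{16}$.
\item If $q=\pm1$ and $p$ is even, then $|f(p/2)|=p/2-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $(\zeta^j-1)\cot\frac{\pi j}p=i(\zeta^j+1)$, the difference in (1) is a sum of two terms of the form $\pm\frac ip\sum_j\cot\frac{\pi qj}p\,\zeta^{ja}$. By Eisenstein's formula for the sawtooth function, each has absolute value at most $1$. For (3), the sum (\ref{lens}) with $q=\pm1$ equals $\pm(2k(p-k)/p-1)$ when $0<k<p$.

For (2) we may assume $p>16$. For $1\le j\le p/4$, let $j'$ be the residue of $qj$ of least absolute value, which is nonzero. Call $j$ \emph{good} if $|j'|\le p/4$ and $R_j=p/(j|j'|)$ is at least $1$. As $\tan x\le4x/\pi$ on $[0,\pi/4]$, the coefficient of $\zeta^{jk}$ in (\ref{lens}) has absolute value at least $R_j/16$ for good $j$.

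By Dirichlet's approximation theorem, for each real $X\in[4,p/4]$ there is a $j\le X$ with $|j'|\le p/X$. Such a $j$ is good. Thus the intervals $[j,p/|j'|]$, for good $j$, cover $[4,p/4]$. Taking logarithms gives $\sum\log R_j\ge\log(p/16)$. Parseval's identity now yields
\[
\max_k|f(k)|^2\ge\frac1{256}\sum R_j^2\ge\frac1{256}\log\frac p{16}.\qedhere
\]
\end{proof}

\section{Untangling a ribbon cobordism}

\subsection{The passing moves}

Let $W$ be a ribbon rational homology cobordism from $Y'$ to $Y$. It has the same number $n$ of 1-handles and 2-handles. Its fundamental group is obtained from $\pi_1Y'$ by adding generators $x_1,\dots,x_n$ and relators $r_1,\dots,r_n$. Each $r_j$ is a word in the letters $x_k^{\pm1}$ with coefficients in $\pi_1Y'$. The matrix $e=(e_{jk})$ of exponent sums is the differential of $C_*(W,Y')$, so $\det e\ne0$.

\begin{lem}[Gerstenhaber--Rothaus]\label{Extend}
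Every bundle on $Y'$ extends over $W$.
\end{lem}

\begin{proof}
Given $V:\pi_1Y'\to U(N)$, evaluating the words $r_j$ defines a map $\Phi:U(N)^n\to U(N)^n$. The extensions of $V$ are the points of $\Phi^{-1}(1,\dots,1)$, so it suffices to show $\deg\Phi\ne0$.

We untangle the attaching circles by two moves. The first deletes a coefficient from a word, and the second passes one letter across an adjacent letter. The first changes $\Phi$ by a homotopy, because $U(N)$ is connected. For the second, recall that $H^*(U(N);\Q)$ is an exterior algebra on $N$ primitive classes. A primitive class $u$ satisfies $(\phi\psi)^*u=\phi^*u+\psi^*u$ for the pointwise product of any two maps $\phi,\psi$ to $U(N)$. So neither move changes $\Phi^*$ on rational cohomology.

Finitely many moves bring us to the untangled case $r_j=x_1^{e_{j1}}\cdots x_n^{e_{jn}}$. There $\Phi^*$ acts on the $n$ copies of each primitive class by the matrix $e$. Therefore $\deg\Phi=(\det e)^N\ne0$.
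\end{proof}

\subsection{Predecessors are uniformly bounded}

\begin{prop}\label{Uniform}
For every $Y$ there is a $C$ such that all predecessors of $Y$ are $C$-bounded.
\end{prop}

\begin{proof}
Let $W$ be as above, and suppose that $\pi_1Y$ has $r$ generators. Viewed from $Y$, the cobordism has only 2-handles and 3-handles, so $\pi_1Y\to\pi_1W$ is onto. Hence $H_1(W;\Z)$ is a quotient of $H_1(Y;\Z)$ by a finite subgroup. It contains $H_1(Y';\Z)$, since $H_2(W,Y';\Z)=\ker e=0$. This bounds the torsion.

Let $V$ be a bundle of rank $N$ on $Y'$, extended over $W$ by Lemma \ref{Extend}, and write $b_j=\dim H_j(W;V)$. Then $b_1\le rN$ and $b_4=0$. Duality and the exact sequence of $(W,\partial W)$ give $b_3\le(r+2)N$. As $\chi(W)=0$, we get $b_2\le b_1+b_3\le(2r+2)N$. Since $\sigma(W)=0$, property (R2) and the same exact sequence give
\[
|\rho(Y',V)|\le|\rho(Y,V)|+(2r+2)N,\qquad \dim H_1(Y';V)\le b_1+b_2\le(3r+2)N .
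\]
Now apply Lemma \ref{CGlem} to $Y$.
\end{proof}

\section{Proof of Theorem \ref{Main}}

By Proposition \ref{Uniform}, it remains to prove a statement about 3-manifolds alone.

\begin{thm}\label{Finite}
For every $C$ and every finite set $\HH$, only finitely many $C$-bounded manifolds have all their hyperbolic pieces in $\HH$.
\end{thm}

Throughout this section $Y$ denotes such a manifold, and a quantity is \emph{bounded} if it is bounded in terms of $C$ and $\HH$. We will bound in turn the number of pieces, the singular fibers, the gluing maps and the Euler numbers.

\subsection{Reduction to the irreducible case}

Suppose $Y=Y_1\#\cdots\#Y_k$ with no $Y_j$ equal to $S^3$. A bundle on $Y_j$ extends trivially over the other summands. This does not decrease $\dim H_1$. It does not change $\rho$ either, by (R2) applied to the trace of the connected sum. So each $Y_j$ is $C$-bounded.

Each $\pi_1Y_j$ has a nontrivial finite quotient, by geometrization and \cite{Hempel}. The product of these quotients, of order $d$ say, defines a cover of $Y$. The graph dual to the lifted spheres has $(k-1)d$ edges and at most $kd/2$ vertices. So (\ref{cover}) gives $k/2-1\le C$. We may therefore assume that $Y$ is irreducible.

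The torsion bound leaves finitely many lens spaces. It also leaves finitely many Anosov torus bundles, since it bounds the trace of the monodromy. Closed hyperbolic manifolds lie in $\HH$. We discard all of these, and two cases remain.
\begin{itemize}
\item $Y$ is Seifert fibered, and we regard it as its own single piece. We choose a fibration with orientable base if there is one. If there is none, the base orbifold has infinite fundamental group.
\item $Y$ has $t\ge1$ JSJ tori. Each piece is hyperbolic, or the twisted $I$-bundle over the Klein bottle, or a Seifert fibered space whose base has negative orbifold Euler characteristic.
\end{itemize}
In the second case we call the last two kinds of pieces \emph{Klein pieces} and \emph{ordinary pieces}. A Klein piece has two fibrations, whose fibers form a basis for the homology of its boundary. The fibers on the two sides of a JSJ torus never agree, for any choice of fibrations.

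\subsection{Covers of the pieces}

A finite cover of a piece $Q$ is \emph{$m$-characteristic} if every lift of a boundary torus $T$ corresponds to the subgroup $m\pi_1T$. For an ordinary piece $Q$, let $\OO_Q$ be the closed orbifold obtained by capping each boundary circle of the base with a cone point of order $m$. It is hyperbolic whenever $m\ge7$.

\begin{lem}\label{Pieces}
There is an $m\ge7$, depending only on $\HH$, with the following property. Let $Q$ be an ordinary piece or a cusped member of $\HH$. Then $Q$ has an $m$-characteristic cover $\tilde Q$ of degree at least $8m^2$ such that the following hold.
\begin{enumerate}
\item If $Q$ is ordinary, then $\tilde Q=\Sigma\times S^1$ for an orientable surface $\Sigma$ of positive genus, and each fiber covers a regular fiber $m$ times.
\item Suppose that a character of finite order is given on each component of $\partial\tilde Q$. If $Q$ is ordinary, suppose that they all take the same value $\epsilon=\pm1$ on the fiber. Then some bundle on $\tilde Q$ restricts on each boundary component to a multiple of the given character.
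\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal N\lhd\pi_1Q$ be normally generated by the subgroups $m\pi_1T$, and put $G=\pi_1Q/\mathcal N$.

Suppose first that $Q$ is ordinary, with regular fiber $h$, and let $m\ge7$ be arbitrary. Killing the $m$th power of a section curve in each boundary torus gives the group of a closed Seifert orbifold over $\OO_Q$. In this group $h$ has infinite order, because $\OO_Q$ is hyperbolic. Killing $h^m$ as well, we see that $G$ is an extension of $\pi_1\OO_Q$ by $\Z/m$, into which each $\pi_1T/m\pi_1T$ injects. Such a group has normal orientable surface subgroups of arbitrarily large finite index. One of them defines a cover satisfying (1).

For (2), write $\pi_1\Sigma=\langle a_i,b_i,d_j\mid\prod[a_i,b_i]=\prod d_j\rangle$. Send the fiber and the boundary curves $d_j$ to the prescribed scalars. Every root of unity is, as a scalar matrix, the commutator of a clock matrix and a shift matrix. So we can satisfy the relation using $a_1$ and $b_1$.

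Now suppose that $Q$ is hyperbolic. Its group is virtually compact special \cite{Wise}. For all sufficiently large and divisible $m$, the following are known.
\begin{itemize}
\item Each $\pi_1T/m\pi_1T$ injects into $G$, and $G$ is infinite and word hyperbolic \cite{Osin}.
\item $G$ is virtually compact special, by the relatively hyperbolic malnormal special quotient theorem \cite[Theorem 15.6]{Wise}, \cite{Einstein}.
\item $\mathcal N$ is the free product of conjugates of the groups $m\pi_1T$, one for each boundary torus of the cover $Q_{\mathcal N}$ defined by $\mathcal N$ \cite[Theorem 5.1]{BSun}.
\end{itemize}
We fix an $m\ge7$ which works for all of $\HH$. Let $G'\lhd G$ be a compact special subgroup of finite index at least $8m^2$. It is torsion-free, so the corresponding cover $\tilde Q$ is $m$-characteristic.

Pull the given characters back to $\partial Q_{\mathcal N}$. By the third fact they define a character $\Theta$ of $\mathcal N$, and $\Theta$ is invariant under conjugation by $\pi_1\tilde Q$. So $E=\pi_1\tilde Q/\ker\Theta$ is a central extension of $G'$ by the finite group $\Theta(\mathcal N)$. The group $E$ is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex, so it is residually finite by Agol's theorem \cite{AgolHaken}. Choose a finite quotient of $E$ into which $\Theta(\mathcal N)$ injects, and induce to it the tautological character of $\Theta(\mathcal N)$. In the resulting representation $\mathcal N$ acts by the scalar $\Theta$, as required.
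\end{proof}

It is important that $m$ does not depend on the Seifert invariants. A Klein piece also has an $m$-characteristic cover, namely $T^2\times I$, of degree $2m^2$. When $t\ge1$, let $d$ be a common multiple of the degrees of these covers. As in \cite{Hempel}, copies of them can be glued to form a cover
\[
\pi:\tilde Y\to Y
\]
of degree $d$, possibly disconnected, in which each JSJ torus has $d/m^2$ lifts.

\subsection{The number of pieces}

Suppose $t\ge2$. Then there are at most $t+1$ pieces, and at most $t$ of them are Klein pieces. Counting the edges and vertices of the graph dual to the lifted tori gives
\[
Cd\ge b_1(\tilde Y)\ge\frac d{m^2}\Bigl(t-\frac t2-\frac{t+1}8\Bigr)\ge\frac{dt}{4m^2}.
\]
So $t$ is bounded.

Next let $Q$ be an ordinary piece. The closed-up base surfaces of its lifts have total Euler characteristic $\frac dm\chi(\OO_Q)$. Their first cohomology injects into $H^1(\tilde Y;\Q)$, by pulling back and extending by zero. Hence $|\chi(\OO_Q)|\le mC$. If $Y$ is Seifert fibered with hyperbolic base, we get the same bound from a cover pulled back from a surface covering the base. Thus in all cases the genus of the base and the number of singular fibers are bounded.

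\subsection{The singular fibers}

Let $Q$ be an ordinary piece, or let $Q=Y$ if $Y$ is Seifert fibered. Let $B$ be its base orbifold, and let $c\in\pi_1B$ be the loop around a cone point of order $p$. We will show that $p$ is bounded, so we assume $p\ge2m$. Covers of bounded degree need not exist at this stage, so we use a continuous family of representations.

\subsubsection{A family of rotations}

We claim that there is an interval $I$ of length $2/m$ such that, for each integer $\ell\in pI$, there is a homomorphism $R_\ell:\pi_1B\to SO(3)$ with the following properties.
\begin{itemize}
\item $R_\ell(c)$ is a rotation through $2\pi\ell/p$.
\item Each boundary loop goes to a rotation through $2\pi/m$.
\item Each other cone loop goes to a conjugacy class independent of $\ell$.
\end{itemize}
If $B$ has positive genus or is nonorientable, this is clear, since every rotation is both a commutator and a square.

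Otherwise $B$ has at least two further cone points or boundary circles. Divide the corresponding generators into two nonempty consecutive groups. We send each group to rotations about a single axis, with product of angle in $[2\pi/m,\pi]$. If the group contains boundary loops, we send its cone loops to the identity and choose directions so that the product has angle $2\pi/m$ or $4\pi/m$. If it does not, we send one cone loop to a rotation of angle in $[2\pi/3,\pi]$, of order dividing its own, and the others to the identity.

Let $\alpha$ and $\alpha'$ be the two angles. As the second axis turns, the total product runs through rotations by every angle from $|\alpha-\alpha'|$ to $\alpha+\alpha'$. This range has length at least $4\pi/m$, which proves the claim. We regard $R_\ell$ as a representation of $\pi_1Q$ which kills the regular fiber $h$.

\subsubsection{Extending the family}

Let $S_j$ be the irreducible representation of $SO(3)$ of dimension $2j+1$. Fix $\ell_0\in pI$ and $k\in\{m-2,m-1\}$. Let $U_\ell$ be the bundle on the double $DQ=Q\cup-Q$ obtained by gluing $S_kR_\ell$ to $S_kR_{\ell_0}$, using any isomorphism over $\partial Q$. We claim that
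\begin{equation}\label{double}
|\rho(DQ,U_\ell)|\ \text{ is bounded.}
\end{equation}
If $Q=Y$, this follows from $C$-boundedness. Otherwise put
\[
E_\ell=S_kR_\ell\oplus\bigoplus_{0\le j<m,\ j\ne k}S_jR_{\ell_0}.
\]
The sum $S_0\oplus\dots\oplus S_{m-1}$ is the tensor square of the $m$-dimensional irreducible representation of $SU(2)$. So a rotation through $2\pi/m$ acts on it with each $m$th root of unity as an eigenvalue of multiplicity $m$. Hence $E_\ell$ restricts on each boundary torus to $m$ copies of the regular representation of $\Z/m$.

The bundle $P=\pi_*\C$ on $Y$ has rank $d$. It restricts on each JSJ torus to $d/m^2$ copies of the regular representation of $(\Z/m)^2$. Over $Q$ it splits as $P^0\oplus P^1$, where $P^0$ is the part fixed by $h$. On each boundary torus, $P^0$ is $d/m^2$ copies of the regular representation of $\Z/m$. Therefore
\[
V_\ell=E_\ell^{\oplus d}\oplus(P^1)^{\oplus m^3}
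\]
has rank $m^3d$ and is isomorphic to $P^{\oplus m^3}$ over $\partial Q$. So it extends over $Y$.

Apply Lemma \ref{Three} to $(Q,V_\ell)$, to $(Q,V_{\ell_0})$, and to the complement of $Q$ with the bundle $P^{\oplus m^3}$. We identify $V_\ell$ with $V_{\ell_0}$ over $\partial Q$ summand by summand, using the identity on the summands they share. Those summands give doubled bundles, which contribute nothing. Since $\partial Q$ has at most $2t$ components, we get
\[
d\,|\rho(DQ,U_\ell)|\le(2C+16t)\,m^3d .
\]
The degree $d$ cancels, and (\ref{double}) follows.

\subsubsection{Isolating the lens space}

Apply Corollary \ref{Cut} to $(DQ,U_\ell)$ and the tori around all singular fibers. Fill the outer side of each torus along $h$, and the inner side along its meridian. The manifold $M'$ depends only on the underlying surface of $B$ and the number of cone points. So it belongs to a finite list, and $\rho(M',U_\ell)$ is bounded by Lemma \ref{CGlem}.

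The lens spaces come in oppositely oriented pairs, one pair for each cone point. The contributions of the cone points other than $c$ cancel. At $c$ the lens space has order $p$, and $c$ is the core of one of its Heegaard solid tori. With $f$ as in (\ref{lens}), we conclude that
\[
\sum_{|j|\le k}\bigl(f(j\ell)-f(j\ell_0)\bigr)
\]
is bounded. Subtract the sum for $k=m-2$ from the sum for $k=m-1$. As $f$ is even, this shows that $f((m-1)\ell)-f((m-1)\ell_0)$ is bounded.

The interval $pI$ contains at least $2p/m-1$ consecutive integers. Since $p\ge2m$, every residue modulo $p$ lies within $m$ of some $(m-1)\ell$. By Lemma \ref{Lens}(1), the oscillation of $f$ is bounded. As $f(0)=0$, Lemma \ref{Lens}(2) shows that $p$ is bounded.

\subsection{The gluing maps}

Suppose that Theorem \ref{Finite} fails, and let $Y_1,Y_2,\dots$ be pairwise distinct manifolds as above. Consider a closed Seifert fibered space with orientable base, multiplicities $p_j$ and Euler number $e\ne0$. Its first homology has torsion of order $|e|\prod p_j$. So only finitely many $Y_i$ are Seifert fibered with orientable base. After passing to a subsequence, either all $Y_i$ are Seifert fibered with nonorientable base, or all have $t\ge1$. In this subsection we assume the latter.

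The pieces now belong to a finite list. So we may assume that all $Y_i$ are built from the same pieces, with the same pairing of boundary tori. Only the gluing maps vary. We use the same covers of the pieces for all $i$, and obtain covers $\tilde Y_i$ of a fixed degree $d$.

The next lemma builds bundles on $\tilde Y_i$ one piece at a time. Derbez and Wang \cite{DW} assemble representations on covers of graph manifolds in a similar way.

\begin{lem}\label{Assemble}
For each JSJ torus $T$ of $Y_i$, let $\theta_T$ be a character of $m\pi_1T$ of finite order. Suppose that the following hold.
\begin{itemize}
\item For each ordinary piece $Q$ there is a sign $\epsilon_Q$, such that $\theta_T$ takes the value $\epsilon_Q$ on the lifted fiber of $Q$ at every boundary torus $T$ of $Q$.
\item If $T$ bounds a Klein piece, then $\theta_T$ kills one of its two lifted fibers.
\end{itemize}
Then some bundle on $\tilde Y_i$ restricts on every lift of every $T$ to a multiple of $\theta_T\oplus\bar\theta_T$.
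\end{lem}

\begin{proof}
On a lift of an ordinary or hyperbolic piece, take $V\oplus\bar V$, with $V$ given by Lemma \ref{Pieces}. A lift of a Klein piece is $T^2\times I$. The identifications of its two ends with $m\pi_1T$ differ by an involution which fixes one fiber and reverses the other. This involution sends $\theta_T$ to $\theta_T$ or to $\bar\theta_T$, so $\theta_T\oplus\bar\theta_T$ extends. Take multiples to make the ranks agree, and glue.
\end{proof}

On each boundary torus of each piece we fix some \emph{preferred slopes}. For an ordinary piece we take the fiber, and for a Klein piece the two fibers. For a hyperbolic piece we take any two distinct slopes.

Let $T$ be a JSJ torus, and let $\alpha$ and $\beta$ be preferred slopes of its two sides. We claim that $p=\Delta(\alpha,\beta)$ is bounded independently of $i$. Assume $p>0$. Let $\theta_T$ be any of the $p$ characters which kill the lifts of $\alpha$ and $\beta$, and let the characters of the other tori be trivial. Lemma \ref{Assemble} gives a bundle $V$ on $\tilde Y_i$, of rank $N$ say.

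Apply Corollary \ref{Cut} to all lifts of JSJ tori. Fill each side along the lift of a fixed preferred slope, using $\alpha$ and $\beta$ over $T$. Then $M'$ is a union of fillings of the covers $\tilde Q$, and it does not depend on $i$. The lens spaces over the other tori carry trivial bundles. Over $T$ we get $d/m^2$ copies of one oriented lens space $L$ of order $p$, each contributing $N\rho(L,\theta_T)$. By (\ref{cover}) and Lemma \ref{CGlem}, the number $\rho(L,\theta_T)$ is bounded independently of $i$ and $\theta_T$. Lemma \ref{Lens}(2) now proves the claim.

It follows that the gluing map at $T$ takes finitely many values, up to Dehn twists along the fibers of adjacent ordinary pieces. Indeed, if one side has two preferred slopes, then the preferred slopes of the other side have finitely many possible images. These images determine the gluing up to finite ambiguity, apart from twists along the fiber when the other side is ordinary. If both sides are ordinary, use the fibers as first basis vectors. The lower left entry of the gluing matrix is then bounded and nonzero, and the twists reduce the diagonal entries modulo it.

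\subsection{The Euler numbers}

Twisting a gluing map along the fiber of an ordinary piece amounts to surgery on a regular fiber. All such surgeries in one piece can be merged into one. So after passing to a subsequence, $Y_i$ is obtained from a fixed member $Y_0$ of the sequence by surgery on one regular fiber in each ordinary piece $Q$. The surgery slope is $\delta+n_{i,Q}h$, where $\delta$ is the meridian of the fiber. Passing to a further subsequence and changing $Y_0$, we may assume that every $n_{i,Q}$ is divisible by $2m$. Since the $Y_i$ are distinct, we may also assume that $|n_{i,Q_0}|\to\infty$ for some piece $Q_0$.

Put $\epsilon_{Q_0}=-1$, and $\epsilon_Q=1$ for the other ordinary pieces. There are characters $\theta_T$ as in Lemma \ref{Assemble}. Indeed, at each torus we only prescribe values on at most two slopes, and these are distinct. We obtain a bundle $V$ on $\tilde Y_0$ in which the lifted fiber $\tilde h$ of each ordinary piece $Q$ has holonomy $\epsilon_Q$.

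The same description holds when the $Y_i$ are Seifert fibered with nonorientable base, with $Q_0=Y_0$ and with $m$ replaced by $1$. In that case let $\tilde Y_0$ be pulled back from a closed orientable surface of positive genus which covers the base orbifold. It is a circle bundle, with relation $\prod[a_j,b_j]=\tilde h^{\,e}$. We get $V$ by sending $\tilde h$ to $-1\in U(2)$ and choosing $[a_1,b_1]=(-1)^e$.

In both cases the surgery slope in $Q$ lifts to $\delta+(n_{i,Q}/m)\tilde h$. Surgery along these lifts turns $\tilde Y_0$ into a cover of $Y_i$ of the same degree. Since $n_{i,Q}/m$ is even, $V$ defines a bundle on this cover.

Apply Corollary \ref{Cut} to the boundaries of the surgery solid tori. Fill the outer sides along $\delta$, and the inner sides along the surgery slopes. Then $M'$ consists of $\tilde Y_0$ and copies of $S^1\times S^2$. The lens spaces over the pieces other than $Q_0$ carry trivial bundles. Those over $Q_0$ are copies of one oriented lens space $L(n,\pm1)$, where $n=|n_{i,Q_0}|/m$. Each carries a multiple of the character of order two. By (\ref{cover}) and Lemma \ref{Lens}(3), the number $n/2-1$ is bounded independently of $i$. This is a contradiction, which proves Theorem \ref{Finite} and hence Theorem \ref{Main}. \qed

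\section{Graph manifolds and branched double covers}

\subsection{Predecessors of a graph manifold}

Theorem \ref{Graph} follows from Theorem \ref{Main}, with $\HH$ empty, and the next lemma. Recall that a closed 3-manifold is a graph manifold exactly when its simplicial volume is zero \cite{Soma}. We use two further results.
\begin{itemize}
\item A closed 3-manifold with positive simplicial volume has a finite cover which maps with degree one onto any given closed oriented 3-manifold \cite[Theorem 1.2]{HSun}.
\item The Borel class $\beta_N\in H^3_c(GL_N(\C);\mathbb R)$ is bounded, and it restricts to the volume class on the standard copy of $SL_2(\C)$ \cite{BBI}.
\end{itemize}
The continuous cohomology of $SL_2(\C)$ vanishes in degrees $1$ and $2$. So on a block diagonal product of copies of $SL_2(\C)$, the class $\beta_N$ is the sum of the volume classes.

\begin{lem}\label{StaysGraph}
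If $Y'\le Y$ and $Y$ is a graph manifold, then so is $Y'$.
\end{lem}

\begin{proof}
Let $X$ be a closed arithmetic hyperbolic 3-manifold, derived from a quaternion algebra over a number field which has a real place \cite{MR}. The algebra ramifies at that place. So there are a representation $u:\pi_1X\to SU(2)$ and a field automorphism $\sigma$ of $\C$ such that $\sigma\circ u$ is conjugate to a lift of the holonomy of $X$.

Suppose that $Y'$ has positive simplicial volume. Choose a cover $Y''\to Y'$ of finite degree $d$ and a map $Y''\to X$ of degree one. Pull $u$ back to $Y''$ and push it forward to $Y'$. By Lemma \ref{Extend}, the resulting bundle extends over the cobordism $W$. Applying $\sigma$ to its holonomy gives $\tau:\pi_1W\to GL_{2d}(\C)$.

Let $\hat Y\to Y'$ be a finite regular cover which factors through $Y''$. On $\hat Y$, the representation $\tau$ is a sum of $d$ pullbacks of the holonomy of $X$, all by maps of the same positive degree. So $\tau^*\beta_{2d}$ is nonzero on $[\hat Y]$, and hence on $[Y']$. But $[Y']$ and $[Y]$ are homologous in $W$. Thus a bounded class is nonzero on $[Y]$, and $Y$ has positive simplicial volume. This is a contradiction.
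\end{proof}

\subsection{Arborescent knots}

Finally, we return to ribbon concordance.

\begin{proof}[Proof of Corollary \ref{Knots}]
If $J\le K$, then the double cover of $S^3\times I$ branched along the concordance shows that $\Sigma(J)\le\Sigma(K)$ \cite{DLVW}. The branched double cover of an arborescent knot is a graph manifold \cite{BoSi}.

If $K$ is arborescent, then Theorem \ref{Graph} and Lemma \ref{StaysGraph} show that $\Sigma(J)$ is one of finitely many graph manifolds. If $K$ is arbitrary and $J$ is arborescent, then the same follows from Theorem \ref{Main}.

It remains to note that a graph manifold is the branched double cover of only finitely many hyperbolic knots. This is a theorem of Paoluzzi \cite{Paoluzzi}; for Seifert fibered spaces it comes from the classification of two-bridge and Montesinos knots.
\end{proof}

\end{document}
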